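\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}

\title{Gaussian isoperimetry for sets of given inradius and the S-inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gaussian measure, isoperimetric inequalities, inradius, S-inequality, Ehrhard's inequality}
\subjclass[2020]{Primary 60E15; Secondary 60G15, 52A40}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
We solve the Gaussian isoperimetric problem for Borel sets whose convex hull has a prescribed inradius. In every dimension, for every inradius and every measure, the minimum is attained by a strip, in general not centred. This sharpens both the Gaussian isoperimetric inequality and the inequality of Lata{\l}a and Oleszkiewicz on which the \emph{S-inequality} rests. It shows that the latter needs neither convexity nor symmetry, which answers questions from Lata{\l}a's 2002 ICM address, and it extends the S-inequality to all convex sets, dilated about an incentre.

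The same method gives an inequality of Ehrhard type for Minkowski sums of convex rotationally symmetric sets in $\R^n$, $\C^n$ and $\mathbb{H}^n$, with cylinders as extremal sets.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. For a Borel set $A$ we write $A^h=\{x \mid \operatorname{dist}(x,A)\le h\}$ and define its Gaussian perimeter by
\[ \gamma^+(A)=\liminf_{h\to0+}\frac{\gamma(A^h)-\gamma(A)}{h}. \]
By $\rho(A)$ we denote the \textbf{inradius} of the convex hull of $A$, that is, the supremum of the radii of the balls contained in this hull. The centres of the balls are arbitrary.

The S-inequality of Lata{\l}a and Oleszkiewicz \cite{LO} says that if $A$ is convex and symmetric and $P=\{|x_1|\le p\}$ has the same measure, then $\gamma(tA)\ge\gamma(tP)$ for $t\ge1$. They deduced it from the isoperimetric inequality
\begin{equation}\label{eq:LO}
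\rho(A)\gamma^+(A)\ge p\,\gamma^+(P),
\end{equation}
which they proved for the same sets by an Ehrhard symmetrization into the plane. Lata{\l}a \cite[Section 5]{Lat} asked whether convexity is needed in \eqref{eq:LO}, and whether symmetry can be dropped for a suitable notion of width. He also pointed out that no functional version was known. To our knowledge these questions have remained open. A general set need not lie in any strip of half-width $\rho(A)$, so the reduction to the plane is not available.

Our main result determines the least perimeter exactly, for every value of the measure and of the inradius.

\begin{thm}\label{thm1}
Let $A\subset\R^n$ be a Borel set with $\gamma(A)>0$ and $\rho(A)\le\rho<\infty$. There is a unique $c\ge0$ such that the strip $S=\{x \mid |x_1-c|\le\rho\}$ satisfies $\gamma(S)=\gamma(A)$. For this strip
\begin{equation}\label{eq:main}\tag{$*$}
\gamma^+(A)\ge\gamma^+(S)\qquad\text{and}\qquad \gamma(A^h)\ge\gamma(S^h)\quad\text{for } h>0 .
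\end{equation}
\end{thm}

As $\rho\to\infty$ the strip becomes a half-space, and \eqref{eq:main} turns into the isoperimetric inequality of Borell \cite{Bor} and Sudakov and Tsirelson \cite{ST}. For finite $\rho$ it also contains \eqref{eq:LO}.

\begin{cor}\label{cor1}
Put $\Psi(p)=\gamma(\{|x_1|\le p\})$.
\begin{enumerate}[(i)]
\item Inequality \eqref{eq:LO} holds for every Borel set $A$ with $\rho(A)<\infty$.
\item Let $K$ be a convex set which has a largest inscribed ball centred at the origin. If $\gamma(K)=\Psi(p)$, then $\gamma(tK)\ge\Psi(tp)$ for $t\ge1$.
\item Let $K$ be any convex set and let $Q(K)=\sup_x\gamma(K+x)$. If $Q(K)=\Psi(p)$, then $Q(tK)\ge\Psi(tp)$ for $t\ge1$.
\end{enumerate}
For $0<t\le1$ the inequalities in (ii) and (iii) are reversed.
\end{cor}

Tkocz \cite{Tk} studied the complex case, in which cylinders take the place of strips. He proved the complex S-inequality for measures up to a constant greater than $0.64$, and showed that the symmetrized isoperimetric inequality fails for large measures. Nayar and Tkocz \cite{NT} settled the unconditional case. Our method uses no symmetrization, and in this setting it handles Minkowski sums as well as dilations.

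Let $\F$ be $\R$, $\C$ or the quaternions $\mathbb{H}$, let $k=\dim_\R\F$, and identify $\F^n$ with $\R^{kn}$. A set is \textbf{rotationally symmetric} if it is invariant under left multiplication by scalars of modulus one. Let $R(K)$ be the radius $p$ of the \textbf{cylinder} $\{z\in\F^n\mid |z_1|\le p\}$ which has the same Gaussian measure as $K$. For positive numbers $a_i$ and positive weights $\lambda_i$ with $\sum\lambda_i=1$ put
\[ N(a,\lambda)=\Big(\sum_i\lambda_i^{1/3}a_i^{2/3}\Big)^{3/2}. \]

\begin{thm}\label{thm2}
Let $K_1,\dots,K_l\subset\F^n$ be convex and rotationally symmetric, with $R_i=R(K_i)\in(0,\infty)$. If $N(a,\lambda)\ge1$, then
\begin{equation}\label{eq:thm2}
R\Big(\sum_i a_iK_i\Big)\ge N(a,\lambda)\Big(\sum_i\lambda_iR_i^{-2}\Big)^{-1/2}.
\end{equation}
In particular, the cylinders $P_i=\{|z_1|\le R_i\}$ satisfy
\begin{equation}\label{eq:cubic}
\gamma\Big(\sum_i a_iK_i\Big)\ge\gamma\Big(\sum_i a_iP_i\Big)
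\quad\text{whenever}\quad
\sum_i a_iR_i^3\le\Big(\sum_i a_iR_i\Big)^3 .
\end{equation}
\end{thm}

The case $l=1$ is the S-inequality, which for $\F=\C$ is the conjecture of \cite{Tk}; it is the first step of our proof. For $l\ge2$ the theorem appears to be new also in $\R^n$. Some condition on the coefficients is needed in \eqref{eq:cubic}, because the literal analogue of Ehrhard's inequality, with $\sum a_i=1$, is false. We refer to Livshyts \cite{Liv} for this and for a conjectural substitute. Several other Gaussian inequalities have recently been freed of the symmetry assumption by a different method, see \cite{MNT,Am}.

Both proofs replace a set by a random level set of its smoothed indicator. This is the evolving set construction of Morris and Peres \cite{MP}, whose version for diffusions is due to Coulibaly-Pasquier and Miclo \cite{CM}. We apply one small step of it to a hypothetical worst counterexample, in the spirit of Borell's proof of Ehrhard's inequality by a maximum principle \cite{Bor2}.

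Section \ref{sec:proof} contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor1}, and Section \ref{sec:rot} that of Theorem \ref{thm2}. In Section \ref{sec:remarks} we give a functional version and some comments. The proofs of the lemmas are collected in Section \ref{sec:lemmas}.

\section{Proof of the main result}\label{sec:proof}

Throughout, $Z$ is a standard normal random variable with density $\varphi$ and distribution function $\Phi$, and $I=\varphi\circ\Phi^{-1}$. The closed unit ball is $B$, and $h_A$ is the support function of $A$. We use the Gaussian isoperimetric inequality in the two forms
\[ \gamma^+(A)\ge I(\gamma(A)),\qquad \Phi^{-1}(\gamma(A^h))\ge\Phi^{-1}(\gamma(A))+h . \]
We begin with three observations.

\begin{enumerate}[(I)]
\item \emph{If $\rho(A')>0$ and $h_{A'}\le ah_A+b$ on the unit sphere, where $a>0$ and $b\in\R$, then $\rho(A')\le a\rho(A)+b$.} Indeed, if the hull of $A'$ contains $y+rB$ and $r>b$, then the closed convex hull of $aA$ contains $y+(r-b)B$. In particular $\rho(A^h)\le\rho(A)+h$.

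\item \emph{We have $\gamma(A)\le\Psi(\rho(A))$.} It is enough to consider a convex body $A$, translated so that its measure is maximal. Then $\int_Ax\dd\gamma=0$, so the origin is at some distance $w\in(0,\rho(A)]$ from the complement of $A$. After a rotation $A\subset\{x_1\le w\}$, and
\[ w\gamma(A)=\int_A(x_1+w)\dd\gamma\le\int_{-w}^w(t+w)\varphi(t)\dd t=w\Psi(w). \]

\item For $0<m\le\Psi(\rho)$ there is exactly one $c\ge0$ such that $m=\Phi(c+\rho)-\Phi(c-\rho)$. Together with (II) this gives the strip $S$. Its perimeter is
\[ G(m,\rho)=\varphi(c-\rho)+\varphi(c+\rho). \]
The function $G$ is continuous, and it is smooth for $m<\Psi(\rho)$.
\end{enumerate}

The following lemma lists what we need to know about $G$. Subscripts denote partial derivatives.

\begin{lm}\label{lm1}
For $0<m<\Psi(\rho)$ we have
\begin{enumerate}[(i)]
\item $G_m=c\coth(c\rho)-\rho$ and $(\rho G)_\rho\ge0$,
\item $G(m,\rho)\le I(m)\exp(\pi^2/(8\rho^2))$,
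\item $\kappa^2G^2G_{mm}+2\kappa GG_{m\rho}+G_{\rho\rho}+\rho G_\rho+G>0$ for every $\kappa\in(0,1)$.
\end{enumerate}
\end{lm}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first show that $\gamma^+(A)\ge G(\gamma(A),\rho)$.

\emph{Step 1. The best constant.} Fix $\delta\in(0,1)$ and put
\[ G^\delta(m,\rho)=(1-\delta)\,G\Big(\frac{m-\delta}{1-\delta},\rho\Big). \]
This function is smooth and positive on the open set
\[ \Omega=\{(m,\rho)\mid \rho>0,\ \delta<m<\delta+(1-\delta)\Psi(\rho)\}, \]
which contains all pairs with $\delta<m\le\Psi(\rho)$. Let $\kappa$ be the infimum of $\gamma^+(A)/G^\delta(\gamma(A),\rho)$ over all pairs $(A,\rho)$ with $\gamma(A)>\delta$ and $\rho(A)\le\rho<\infty$. It suffices to prove that $\kappa\ge1$ and then let $\delta\to0$. Suppose that $\kappa<1$.

By Lemma \ref{lm1}(ii) and the concavity of $I$,
\begin{equation}\label{eq:Gdelta}
G^\delta(m,\rho)\le(1-\delta)I\Big(\frac{m-\delta}{1-\delta}\Big)e^{\pi^2/(8\rho^2)}\le I(m)e^{\pi^2/(8\rho^2)} .
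\end{equation}
Hence our ratio is at least $e^{-\pi^2/(8\rho^2)}$. Since $\rho>\Psi^{-1}(\delta)$ by (II), we get $\kappa>0$. Since $\kappa<1$, the numbers $\rho$ stay bounded along a minimizing sequence. We may thus assume that along this sequence $(\gamma(A),\rho)\to(m_0,\rho_0)$, where $\delta\le m_0\le\Psi(\rho_0)$. If $m_0=\delta$, then $G^\delta\to0$ by \eqref{eq:Gdelta}, while $\liminf\gamma^+(A)\ge I(\delta)>0$, which is impossible. So $(m_0,\rho_0)\in\Omega$.

Let $\chi$ be smooth and compactly supported in $\Omega$, with $0\le\chi\le1$ and $\chi=1$ near $(m_0,\rho_0)$. Then $W=\kappa\chi G^\delta$, extended by zero, is a smooth compactly supported function on $\R^2$, and
\begin{equation}\label{eq:W}
\gamma^+(E)\ge W(\gamma(E),r)\qquad\text{for all Borel $E$ and all } r\ge\rho(E).
\end{equation}
For each small $\e>0$ choose a member $(A,\rho)$ of the sequence such that, with $\mu=\gamma(A)$,
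\begin{equation}\label{eq:near}
|\mu-m_0|+|\rho-\rho_0|\le\e,\qquad \gamma^+(A)\le W(\mu,\rho)+\e^3 .
\end{equation}

\emph{Step 2. Level sets.} Put $\eta=(1+\e^2)^{-1/2}$, $\sigma=\e\eta$ and
\[ E_x=\frac{A-\eta x}{\sigma},\qquad f(x)=\gamma(E_x),\qquad v=\Phi^{-1}\circ f . \]
Thus $f$ is the image of the indicator of $A$ under the Ornstein--Uhlenbeck semigroup, $0<f<1$ and $\int f\dd\gamma=\mu$. We need two estimates of Bakry and Ledoux \cite{BL}:
\begin{equation}\label{eq:BL}
|\nabla v|\le1/\e,\qquad \int\varphi(v)\dd\gamma\le\sigma\gamma^+(A).
\end{equation}
The first holds because $\e\nabla f(x)=\int_{E_x}y\dd\gamma(y)$, and this vector is longest, of length $I(f(x))$, when $E_x$ is a half-space. For the second, let $f_h$ be built from $A^h$ in the same way as $f$ from $A$. The isoperimetric inequality for $E_x$ reads $I(f)\le\sigma\liminf_{h\to0+}(f_h-f)/h$, and Fatou's lemma applies.

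For $z\in\R$ define
\[ A_z=\{v>-z\},\qquad m(z)=\gamma(A_z),\qquad r(z)=\rho\sqrt{1+\e^2}+\e z . \]
The Stieltjes measure $\mathrm{d}m$ is the law of $-v$, and $\E m(Z)=\int\Phi(v)\dd\gamma=\mu$. Comparing $A$ with its supporting half-spaces, we get $\sigma v(x)\le h_A(\theta)-\eta\s{x}{\theta}$ for all unit vectors $\theta$. By (I), the open set $A_z$ is therefore empty or satisfies $\rho(A_z)\le r(z)$. In both cases \eqref{eq:W} and $W(0,\cdot)=0$ give
\[ \gamma^+(A_z)\ge w(z):=W(m(z),r(z)). \]
By \eqref{eq:BL}, $(A_z)^{\e h}\subset A_{z+h'}$ for $h'>h>0$. So $m'(z)\ge\e w(z)$ almost everywhere, and $\mathrm{d}\nu=\mathrm{d}m-\e w(z)\dd z$ is a nonnegative measure of mass at most one. The second estimate in \eqref{eq:BL}, together with \eqref{eq:near}, yields
\begin{equation}\label{eq:D}
0\le D:=\frac1\e\int\varphi\dd\nu\le\eta\big(W(\mu,\rho)+\e^3\big)-\E w(Z).
\end{equation}

\emph{Step 3. The measure of the level sets.} We claim that
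\begin{equation}\label{eq:L2}
\frac{m(Z)-\mu}{\e}\longrightarrow W(m_0,\rho_0)\,Z\qquad\text{in $L^2$ as }\e\to0 .
\end{equation}
Write
\begin{equation}\label{eq:split}
m(z)=m(0)+\e\int_0^zw(t)\dd t+L(z),
\end{equation}
where $L(z)=\nu([0,z))$ for $z\ge0$ and $L(z)=-\nu([z,0))$ for $z<0$. As $|L|\le1$ and $\Phi(-|t|)\le2\varphi(t)$, we have
\[ \E L(Z)^2\le\E|L(Z)|=\int\Phi(-|t|)\dd\nu(t)\le2\e D . \]
Let $V$ be the variance of $m(Z)$. From \eqref{eq:split} we obtain $V\le C\e^2+4\e D$; here and below $C$ does not depend on $\e$. Next, expand $W$ at $(\mu,\rho)$ in \eqref{eq:D}. Since $\E m(Z)=\mu$ and $\E r(Z)=\rho+O(\e^2)$, we obtain $D\le C(V+\e^2)$. For small $\e$ these two bounds give
\[ V=O(\e^2),\qquad D=O(\e^2),\qquad \E L(Z)^2=O(\e^3). \]
Because $m$ is monotone and $V\to0$, we have $m(z)\to m_0$ for every $z$. So $w\to W(m_0,\rho_0)$ pointwise and boundedly. Now \eqref{eq:split} shows that $(m(Z)-m(0))/\e\to W(m_0,\rho_0)Z$ in $L^2$. Subtracting the means we get \eqref{eq:L2}.

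\emph{Step 4. The contradiction.} The Hessian of $W$ is bounded and continuous. Hence \eqref{eq:L2} and Taylor's formula give
\[ \E w(Z)=W(\mu,\rho)+\frac{\e^2}{2}\big(W^2W_{mm}+2WW_{m\rho}+W_{\rho\rho}+\rho_0W_\rho\big)+o(\e^2), \]
where the bracket is evaluated at $(m_0,\rho_0)$. We insert this into \eqref{eq:D}, use $\eta=1-\e^2/2+o(\e^2)$ and let $\e\to0$. The result is
\[ W^2W_{mm}+2WW_{m\rho}+W_{\rho\rho}+\rho_0W_\rho+W\le0\qquad\text{at }(m_0,\rho_0). \]
The left-hand side equals $\kappa(1-\delta)$ times the expression in Lemma \ref{lm1}(iii), taken at $((m_0-\delta)/(1-\delta),\rho_0)$, so it is positive. This contradiction proves the first inequality in \eqref{eq:main}.

\emph{Step 5. Neighbourhoods.} Let $M(h)=\gamma(A^h)$ and $M_S(h)=\gamma(S^h)$. By (I) and the part already proved, $M'\ge G(M,\rho+h)$ almost everywhere, while $M_S'=G(M_S,\rho+h)$. Both functions take values in $[\gamma(A),\Psi(\rho+h)]$. By Lemma \ref{lm1}(i), $G$ is Lipschitz in $m$ there, uniformly for bounded $h$. Suppose that $\Delta=M_S-M$ is positive at $h_1$, and let $h_0=\sup\{h\le h_1\mid\Delta(h)\le0\}$. Since $M$ is nondecreasing, $\Delta(h_0)\le0$ and $0<\Delta(h)\le C\int_{h_0}^h\Delta$ on $(h_0,h_1]$. This contradicts Gronwall's lemma.
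\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\gamma(A)=m=\Psi(p)>0$ and $\rho=\rho(A)<\infty$. Then $\rho\ge p$ by (II), and Lemma \ref{lm1}(i) gives
\[ \rho\gamma^+(A)\ge\rho G(m,\rho)\ge pG(m,p)=p\Psi'(p), \]
which is (i). Applied to the strips $S^h$, this shows that $u(h)=\Psi^{-1}(\gamma(S^h))$ satisfies $u'\ge u/(\rho+h)$. Therefore \eqref{eq:main} implies
\begin{equation}\label{eq:par}
\gamma\big(A^{(t-1)\rho}\big)\ge\Psi(tp),\qquad t\ge1 .
\end{equation}
If a convex set $K$ contains $y+rB$, then $tK\supset K+(t-1)y+(t-1)rB$. Boundaries of convex sets have measure zero. So (ii) follows from \eqref{eq:par} with $y=0$ and $r=\rho(K)$. For (iii), note that $Q(K)<1$ forces $\rho(K)<\infty$, apply \eqref{eq:par} to all translates of $K$ and let $r\uparrow\rho(K)$. For $t\le1$ we use the same statements with $tK$ and $1/t$ in place of $K$ and $t$.
\end{proof}

\section{Rotationally symmetric sets}\label{sec:rot}

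In this section we prove Theorem \ref{thm2}. We use Ehrhard's inequality \cite{Ehr}: the function $\Phi^{-1}\circ\gamma$ is concave along Minkowski convex combinations of convex sets. As before, we cut off small measures. Fix $\delta\in(0,1)$, let $\Psi_k(p)$ be the measure of the cylinder of radius $p$, and put
\[ F=\delta+(1-\delta)\Psi_k,\qquad r(K)=F^{-1}(\gamma(K)),\qquad x(K)=r(K)^{-2}, \]
with $x(\F^n)=0$. Let $\K$ be the class of closed convex rotationally symmetric sets with $\delta<\gamma(K)<1$. We shall prove \eqref{eq:thm2} for sets in $\K$, with $r$ in place of $R$, and then let $\delta\to0$.

\begin{lm}\label{lm2}
Let $\xi=\Phi^{-1}\circ F$. There is a constant $C_0$ such that $|\xi(r)-r|\le C_0$ for $r\ge0$. Moreover, the function $s\mapsto\xi(e^s)$ is convex.
\end{lm}

By Ehrhard's inequality and this lemma, $\log r$ is concave along Minkowski convex combinations.

Let $K\in\K$ and let $wB$ be the largest centred ball in $K$. Then $K\subset\{z\mid\operatorname{Re}\sum_jz_j\bar\theta_j\le w\}$ for some unit vector $\theta$. By rotational symmetry $K$ lies in a cylinder of radius $w$. Hence $w\ge R(K)\ge\max(r(K),w_0)$, where $w_0=\Psi_k^{-1}(\delta)$. Since $tK\supset K^{(t-1)w}$ for $t\ge1$, we obtain
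\begin{gather}
\xi(r(tK))\ge\xi(r(K))+(t-1)\max(r(K),w_0),\label{eq:growth}\\
\alpha(K):=\frac{\mathrm{d}}{\mathrm{d}t}\log r(tK)\Big|_{t=1}\ \ge\ p(K):=\frac{\gamma^+(K)}{F'(r(K))}>0 .\label{eq:alpha}
\end{gather}
Also, the gauges of the sets in $\K$ are $1/w_0$-Lipschitz. So every sequence in $\K$ has a subsequence whose gauges converge uniformly on the sphere, and then the measures converge as well.

For a closed convex set $A$, $\sigma>0$ and $z\in\R$ put
\[ A[\sigma,z]=\{v\mid\gamma((A-v)/\sigma)\ge\Phi(-z)\}. \]

\begin{lm}\label{lm3}
\begin{enumerate}[(i)]
\item The set $A[\sigma,z]$ is closed and convex, and it is rotationally symmetric if $A$ is. If $A_1+A_2\subset A$, then
\[ A_1[\sigma_1,z]+A_2[\sigma_2,z]\subset A[\sigma_1+\sigma_2,z]. \]
\item Let $K\in\K$, $a,\sigma>0$, and define the random set
\[ K^{(\e)}=\frac{(aK)[\e\sigma,Z]}{\sqrt{a^2-\e^2\sigma^2}} . \]
Put $m=\gamma(K)$ and $b=\sigma\gamma^+(K)/a$. For small $\e$ we have $K^{(\e)}\in\K$ on the event $\{|Z|\le\e^{-1/2}\}$. Let $\E'$ be the expectation conditioned on this event. If $u$ is smooth near $m$, then
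\begin{align*}
u(\gamma(K^{(\e)}))&=u(m)+\e bu'(m)Z+o(\e)\quad\text{in probability},\\
\E'u(\gamma(K^{(\e)}))&=u(m)+\tfrac12\e^2b^2u''(m)+o(\e^2).
\end{align*}
\end{enumerate}
\end{lm}

We shall take for $u$ the functions $\log r$ and $x=r^{-2}$ of the variable $m=F(r)$. Since $F''=((k-1)/r-r)F'$, we have $(\log r)_m=1/(rF'(r))$ and
\begin{equation}\label{eq:second}
(\log r)_{mm}=(r^2-k)(\log r)_m^2,\qquad x_{mm}=\frac{(k+2)x-1}{2x^2}\,x_m^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1. One set.} We show that
\begin{equation}\label{eq:S}
r(tK)\ge t\,r(K)\qquad\text{for }K\in\K,\ t\ge1 .
\end{equation}
Suppose that the supremum $\tau$ of $t\,r(K)/r(tK)$ exceeds $1$. Take a maximizing sequence along which this ratio is at least some $\tau'>1$. By \eqref{eq:growth} and Lemma \ref{lm2},
\[ r(tK)\ge t\,r(K)-2C_0\ge\tau'r(tK)-2C_0 . \]
So $r(tK)$ is bounded, and by \eqref{eq:growth} so is $t$. As $t\ge\tau'$, \eqref{eq:growth} also bounds $r(tK)$ away from zero. The same then holds for $r(K)\ge r(tK)/t$. Hence $\tau$ is attained at some $K\in\K$ and $t>1$. Varying the pair as $(sK,t/s)$ we see that $\alpha(K)=1$, so $p(K)\le1$ by \eqref{eq:alpha}.

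Put $a_1=1$, $a_2=1/t$, $K_i=K/a_i$, $r_i=r(K_i)$ and $p_i=p(K_i)$. Apply Lemma \ref{lm3} to $K_i$ with $a=a_i$ and $\sigma=1$, and let
\[ \ell_i=\log r(K_i^{(\e)})+\tfrac12\log(a_i^2-\e^2). \]
The two random sets are dilates of $K[\e,Z]$. Therefore $\ell_1-\ell_2\le\log\tau=\log(a_1r_1/(a_2r_2))$. The coefficient of $\e Z$ in $\ell_i$ is $s_i=p_i/(a_ir_i)$. As $Z$ takes both signs, $s_1=s_2$, that is, $p_1=\tau p_2$. By \eqref{eq:second},
\[ \E'\ell_i=\log(a_ir_i)+\frac{\e^2}{2}\Big(\frac{p_i^2-1}{a_i^2}-ks_i^2\Big)+o(\e^2). \]
Hence $1-p_1^2\ge t^2(1-p_2^2)$. This is impossible, since $0<p_2<p_1\le1$. So \eqref{eq:S} holds, and in particular $\alpha\ge1$ on $\K$.

\emph{Step 2. Two sets: an extremal configuration.} We want to prove
\begin{equation}\label{eq:two}
x(a_1K_1+a_2K_2)\le\lambda_1x(K_1)+\lambda_2x(K_2)
\end{equation}
for $K_1,K_2\in\K$ and $N=N(a,\lambda)\ge1$. Let $K$ be the closure of $a_1K_1+a_2K_2$, and write $r$, $x$, $r_i$, $x_i$ for the values at $K$ and $K_i$. Call a configuration \emph{bad} if $N>1$ and $x\ge\sum\lambda_ix_i$. By continuity under the scaling of $a$, it is enough to show that there are no bad configurations. Suppose that there are, and let $\tau$ be the supremum of $N$ over them. We first check that it is attained.

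Take a maximizing sequence with $N\ge\tau'>1$. H\"older's inequality gives
\[ \bar a:=a_1+a_2\ge N,\qquad \sum a_ir_i\ge N\Big(\sum\lambda_ix_i\Big)^{-1/2}\ge Nr . \]
Since $K/\bar a\in\K$, \eqref{eq:growth} bounds $r$ away from zero. Ehrhard's inequality for the sets $\bar aK_i$ with the weights $a_i/\bar a$, together with Lemma \ref{lm2} and \eqref{eq:S}, gives
\[ r\ge\sum a_ir_i-2C_0\ge\tau'r-2C_0 . \]
So $r$ and $a_ir_i$ are bounded. The $a_i$ are bounded too, because $a_iw_0B\subset K$. If $\lambda_1a_1^2\to0$ along a subsequence, then eventually $\lambda_2a_2^2>1$. In that case \eqref{eq:S} gives $x\le x_2/a_2^2<\lambda_2x_2$, which is excluded. The same applies to the other index. Thus the $a_i$ and $\lambda_i$ stay away from zero, and consequently $r_i$ and $x_i\le x/\lambda_i$ are bounded. Pass to a convergent subsequence. The sum of the limit sets is contained in the limit of the sums, so the limit configuration is bad and has $N=\tau<\infty$.

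We fix this configuration. By the definition of $\tau$ and continuity,
\begin{equation}\label{eq:max}
\text{\eqref{eq:two} holds for every configuration with $N\ge\tau$.}
\end{equation}
In particular $x=\sum\lambda_ix_i$.

\emph{Step 3. Varying the coefficients.} Define $y_i>0$ by $a_i=\tau\lambda_iy_i^{3/2}$. Then $\sum\lambda_iy_i=1$ and $\partial\log N/\partial\log a_i=\lambda_iy_i$. We claim that
\begin{equation}\label{eq:jensen}
\sum_i\lambda_i\Big(\frac{x_i}{xy_i}\Big)^2\le1 .
\end{equation}
The function $f(a')=\log r(a_1'K_1+a_2'K_2)$ is finite and concave near $a$. Let $g$ be a supergradient at $a$. By \eqref{eq:max}, $f\ge f(a)$ on the curve $N(\cdot,\lambda)=\tau$, so $g$ is normal to this curve. Also $\s{g}{a}=\alpha:=\alpha(K)\ge1$. Hence $g_i=\alpha\lambda_iy_i/a_i$.

For weights $\lambda'$ near $\lambda$ put $y=\sum\lambda_i'y_i$ and $a_i'=\tau\lambda_i'(y_i/y)^{3/2}$. Then $N(a',\lambda')=\tau$ and $\s{g}{a'}=\alpha y^{-1/2}$. So \eqref{eq:max} gives
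\[ \sum\lambda_i'x_i\ge e^{-2f(a')}\ge x\exp\big(2\alpha(1-y^{-1/2})\big), \]
with equality at $\lambda'=\lambda$. Comparing the first derivatives we find that $x_2-x_1=\alpha x(y_2-y_1)$, that is,
\[ x_i=x\big(1+\alpha(y_i-1)\big). \]
If $y_1=y_2=1$, then \eqref{eq:jensen} is clear. Otherwise the second derivatives give $\alpha^2-\frac32\alpha\le0$, so $\beta=\alpha-1\in[0,\frac12]$. From $x_i>0$ we get $y_i>\beta/\alpha\ge\beta/2$. With $u_i=1-1/y_i$ it follows that
\[ \Big(\frac{x_i}{xy_i}\Big)^2=(1+\beta u_i)^2\le1+2\beta(u_i+y_iu_i^2)=1+2\beta(y_i-1). \]
Averaging with the weights $\lambda_i$ proves \eqref{eq:jensen}.

\emph{Step 4. Varying the sets.} Let $\sigma_1,\sigma_2>0$ with $\sigma_1+\sigma_2=1$. Apply Lemma \ref{lm3} to $K_i$ with the parameters $a_i,\sigma_i$, and to $K$ with $a=\sigma=1$. By part (i),
\[ K^{(\e)}\supset a_1'K_1^{(\e)}+a_2'K_2^{(\e)},\qquad a_i'=\sqrt{\frac{a_i^2-\e^2\sigma_i^2}{1-\e^2}}, \]
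and
\begin{equation}\label{eq:N}
\log\frac{N(a',\lambda)}{\tau}=\frac{\e^2}{2}\Big(1-\sum_i\frac{\lambda_iy_i\sigma_i^2}{a_i^2}\Big)+o(\e^2).
\end{equation}
By part (ii), the coefficients of $\e Z$ in $x(K^{(\e)})$ and $x(K_i^{(\e)})$ have the form $q$ and $q_i\sigma_i$, where $q,q_1,q_2$ do not depend on $\sigma_1,\sigma_2$. A dilation by $1+O(\e^2)$ changes the measure of any set by $O(\e^2)$. So \eqref{eq:max} and \eqref{eq:N} give $x(K^{(\e)})\le\sum\lambda_ix(K_i^{(\e)})+O(\e^2)$. Hence $q=\sum\lambda_iq_i\sigma_i$ for every choice of $\sigma_1,\sigma_2$, which means that $q_i=q/\lambda_i$.

Now choose $\sigma_i=\lambda_ix_i/x$. By \eqref{eq:jensen}, the sum in \eqref{eq:N} is at most $\tau^{-2}<1$. We apply \eqref{eq:max} with the coefficients $\tau a_i'/N(a',\lambda)$, and then \eqref{eq:S}. For some $c>0$ and all small $\e$ this gives
\begin{equation}\label{eq:gain}
x(K^{(\e)})\le(1-c\e^2)\sum\lambda_ix(K_i^{(\e)})\qquad\text{when }|Z|\le\e^{-1/2}.
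\end{equation}
On the other hand $q_i\sigma_i=qx_i/x$, so Lemma \ref{lm3} and \eqref{eq:second} give
\begin{align*}
\E'x(K_i^{(\e)})&=x_i+\frac{\e^2q^2}{4x^2}\big((k+2)x_i-1\big)+o(\e^2),\\
\E'x(K^{(\e)})&=x+\frac{\e^2q^2}{4x^2}\big((k+2)x-1\big)+o(\e^2).
\end{align*}
Since $x=\sum\lambda_ix_i$, we get $\E'x(K^{(\e)})=\sum\lambda_i\E'x(K_i^{(\e)})+o(\e^2)$. This contradicts \eqref{eq:gain} and proves \eqref{eq:two}.

\emph{Step 5. Conclusion.} Inequality \eqref{eq:two} extends to $l$ sets by induction. Indeed, put $\lambda_0=\lambda_1+\lambda_2$, define $a_0$ by $\lambda_0^{1/3}a_0^{2/3}=\lambda_1^{1/3}a_1^{2/3}+\lambda_2^{1/3}a_2^{2/3}$, and let $K_0$ be the closure of $(a_1K_1+a_2K_2)/a_0$. Then $\lambda_0x(K_0)\le\lambda_1x_1+\lambda_2x_2$ by \eqref{eq:two}, and replacing the first two sets by $K_0$ does not change $N$. Applying the result to the coefficients $a_i/N$ and using \eqref{eq:S}, we obtain \eqref{eq:thm2}. Finally, take $\lambda_i$ proportional to $a_iR_i^3$. Then $N^2=(\sum a_iR_i)^3/\sum a_iR_i^3$ and the right-hand side of \eqref{eq:thm2} equals $\sum a_iR_i$. This gives \eqref{eq:cubic}.
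\end{proof}

\section{Some remarks}\label{sec:remarks}

\begin{remark}
Theorem \ref{thm1} has a functional form, which refines Bobkov's inequality \cite{Bob}. Let $f\colon\R^n\to[0,1)$ be smooth and compactly supported, with $\int f\dd\gamma=\Psi(p)>0$, and let $\rho=\rho(\operatorname{supp}f)$. Then
\[ \int\sqrt{I(f)^2+|\nabla f|^2}\dd\gamma\ \ge\ G\Big(\int f\dd\gamma,\rho\Big)\ \ge\ \frac{p\Psi'(p)}{\rho}. \]
Indeed, let $\Phi(-L)$ be a regular value of $f$. The compact set $\{(x,y)\mid -L\le y\le\Phi^{-1}(f(x))\}\subset\R^{n+1}$ has a Lipschitz boundary, and its hull has inradius at most $\rho$. Its perimeter exceeds the left-hand side by at most $\varphi(L)$. It remains to apply Theorem \ref{thm1} and let $L\to\infty$.
\end{remark}

\begin{remark}
Let $(X_1,\dots,X_l)$ be a nonzero centred Gaussian vector, and suppose that some convex combination of the coordinates of maximal variance vanishes. This holds, for instance, if the variances are equal and $\sum X_i=0$. Write $X_i=\s{v_i}{\cdot}$ and $M=\max_iX_i$. The sets $\{M\le t\}$ have a largest inscribed ball centred at the origin. So, by Corollary \ref{cor1}(ii), $\Psi^{-1}(\mathbb{P}(M\le t))/t$ is nondecreasing in $t>0$. Szarek's argument from \cite{LO} uses only this property, and it gives
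\[ \frac{(\E M^p)^{1/p}}{(\E M^q)^{1/q}}\le\frac{(\E|Z|^p)^{1/p}}{(\E|Z|^q)^{1/q}},\qquad p\ge q>0 . \]
Thus the optimal moment comparison for Gaussian norms holds for these one-sided maxima as well.
\end{remark}

\begin{remark}
If a convex set $K$ has its Gaussian barycentre at the origin, then $Q(K)=\gamma(K)$ by log-concavity. Hence Corollary \ref{cor1}(iii) gives $\gamma(tK)\le\Psi(tp)$ for $0<t\le1$, where $\Psi(p)=\gamma(K)$. For $t>1$ it gives the lower bound only for a translate of $tK$.
\end{remark}

\begin{remark}
By H\"older's inequality, $N(a,\lambda)\ge1$ is exactly the condition under which parallel cylinders satisfy $R(\sum a_iK_i)^{-2}\le\sum\lambda_iR(K_i)^{-2}$. So Theorem \ref{thm2} finds all the coefficients for which this inequality is valid. Taking $K_i=K/\sqrt{T_i}$, $T=\sum\lambda_iT_i$ and $a_i=\lambda_i(T_i/T)^{3/2}$, we see that $T\mapsto R(K/\sqrt T)^{-2}$ is convex. In $\C^n$ this says that
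\[ T\longmapsto\frac{-1}{\log\big(1-\gamma(K/\sqrt T)\big)} \]
is convex. The S-inequality is the weaker statement that this function divided by $T$ is nondecreasing.

The exponent $-2$ cannot be replaced by a positive exponent $q$. That would make $s\mapsto R(s^{1/q}B)^q$ concave, whereas in $\F^n$ this function is of order $s^n$ near zero. We do not know whether the geometric mean is admissible. A positive answer would sharpen the B-inequality of \cite{CFM}.
\end{remark}

\section{Technical lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lm1}]
Put $a=c-\rho$, $b=c+\rho$, $u=\varphi(a)$, $v=\varphi(b)$ and $t=c\rho$. Then $G=u+v$ and $(u+v)/(u-v)=\coth t$. In the coordinates $(c,\rho)$ we have $\mathrm{d}m=(v-u)\dd c+G\dd\rho$. Hence $c_\rho=\coth t$ at fixed $m$, and the derivative in $\rho$ at fixed $c$ is $\partial=G\partial_m+\partial_\rho$. Direct differentiation gives
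\[ G_m=\frac{au+bv}{u-v}=c\coth t-\rho,\qquad \partial G=au-bv,\qquad \partial^2G=a^2u+b^2v-G, \]
and so
\[ G_\rho=\partial G-GG_m=-\frac{4cuv}{u-v}=-\frac{2c}{\sinh2t}\,G . \]
As $\sinh2t\ge2t$, part (i) follows.

For (ii), fix $m$ and let $c(r)$ be the centre which corresponds to the half-width $r\ge\rho$. Then $c(r)\ge r-\rho$, and $G(m,r)\to I(m)$ as $r\to\infty$. The function $2c/\sinh(2cr)$ decreases in both variables, so
\[ \log\frac{G(m,\rho)}{I(m)}=\int_\rho^\infty\frac{2c(r)}{\sinh(2c(r)r)}\dd r\le\int_0^\infty\frac{2s}{\sinh(2\rho s)}\dd s=\frac{\pi^2}{8\rho^2}. \]

Denote the expression in (iii) by $H(\kappa)$. Since
\[ \partial^2G=G^2G_{mm}+2GG_{m\rho}+G_{\rho\rho}+G_m\,\partial G, \]
we have
\[ H(1)=a^2u+b^2v-\frac{a^2u^2-b^2v^2}{u-v}+\rho G_\rho=\frac{(b^2-a^2)uv-4c\rho uv}{u-v}=0 . \]
Put $E=\coth t\,(\coth t-t/\sinh^2t)$. Then $E\le1$, because $t\coth t\ge1$. Differentiating $G_m=c\coth t-\rho$ we get $GG_{mm}=-E$ and $G_{m\rho}=E-1-c^2/\sinh^2t$. Therefore
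\[ H(\kappa)=H(\kappa)-H(1)=(1-\kappa)\,G\,\Big(2+\frac{2c^2}{\sinh^2t}-(1-\kappa)E\Big)>0 . \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm2}]
The function $\xi$ is continuous on $[0,\infty)$. For large $r$ the tail $1-F(r)$ is of order $r^{k-2}e^{-r^2/2}$, so it lies between $\Phi(-r-1)$ and $\Phi(-r+1)$. This proves the first assertion.

Let $\theta(s)=\xi(r)$, where $r=e^s$. The product $\varphi(\theta)\theta'$ is a constant multiple of $r^ke^{-r^2/2}$. Thus $E=\theta''/\theta'$ satisfies $E=\theta\theta'+k-r^2$, and
\begin{align*}
E'&=(\theta')^2+\theta\theta'E-2r^2,\\
E''&=2(\theta')^2E+(E'+2r^2)E+\theta\theta'E'-4r^2 .
\end{align*}
It follows that $E$ has no negative local minimum. If $E(s_0)<0$, then $E\le E(s_0)$ on one of the two half-lines with endpoint $s_0$. On the right half-line this would make $\theta'$ decay exponentially, although $\theta\to\infty$. On the left one it would make $\theta'$ grow exponentially as $s\to-\infty$, although $\theta>\Phi^{-1}(\delta)$. So $E\ge0$.
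\end{proof}

\begin{proof}[Proof of Lemma \ref{lm3}]
(i) The function $v\mapsto\gamma((A-v)/\sigma)$ is continuous and log-concave, and it has the symmetries of $A$. The set $(A-v_1-v_2)/(\sigma_1+\sigma_2)$ contains a convex combination of the sets $(A_i-v_i)/\sigma_i$. By log-concavity its measure is at least the smaller of their measures, which gives the inclusion.

(ii) By scaling we may assume that $a=\sigma=1$. Let $m_\e(z)$ be the value of $\gamma(K^{(\e)})$ at $Z=z$. A point $v$ belongs to $K[\e,Z]$ with probability $\gamma((K-v)/\e)$. Integrating this against the Gaussian measure of variance $1-\e^2$ we get $\E m_\e(Z)=m$.

For $y\in\R$ let $K_y=\{v\mid\s{v}{\theta}\le h_K(\theta)+y\text{ for all unit }\theta\}$ be the outer or inner parallel set, the scalar product being the real one. As $K$ is convex with nonempty interior, $y\mapsto\gamma(K_y)$ is differentiable at $0$. Both one-sided derivatives equal the integral of the Gaussian density over $\partial K$, which is $b=\gamma^+(K)$. In particular $|\gamma(K_y)-m|\le C|y|$. If $M$ is such that $\gamma(MB)=1/2$, then
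\[ K_{-\e(M+|z|)}\subset K[\e,z]\subset K_{\e z}. \]
The first inclusion holds because $\gamma((M+|z|)B)\ge\Phi(|z|)$, and the second follows by comparison with supporting half-spaces. Dividing a set by $\sqrt{1-\e^2}$ changes its measure by $O(\e^2)$, uniformly in the set. Hence
\[ d_\e(z)=\frac{m_\e(z)-m}{\e}-bz \]
satisfies $|d_\e(z)|\le C(1+|z|)$, $\limsup_{\e\to0}d_\e(z)\le0$ and $\E d_\e(Z)=0$. By dominated convergence $\E|d_\e(Z)|=2\E\max(d_\e(Z),0)\to0$, and then $d_\e(Z)\to0$ in $L^2$ as well.

On the event $\{|Z|\le\e^{-1/2}\}$ we have $|m_\e(Z)-m|\le C\sqrt\e$, so $K^{(\e)}\in\K$ for small $\e$. The complement of this event has probability $o(\e^2)$. Both expansions now follow from Taylor's formula.
\end{proof}

\end{document}
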